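# Parallel Vertex Connectivity in Depth Independent of the Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the vertex connectivity $\kappa$ of an undirected graph with $n$ vertices and $m$ edges can be computed in $n^{o(1)}$ depth, whatever the value of $\kappa$, with $m^{1+o(1)}\kappa^{1.38}$ work. Previous algorithms have depth polynomial in $\kappa$ or need $n^{\omega}$ work, the cost of multiplying $n\times n$ matrices. For two given vertices, the work drops to $(m+n\kappa^{1.38})\,n^{o(1)}$, where $\kappa$ is their connectivity. We also give a $(1+\epsilon)$-approximation of the vertex connectivity with almost-linear work and $n^{o(1)}$ depth. Our algorithms are randomized. They rest on a parallel treewidth reduction that preserves a minimum vertex cut, and on a parallel construction of fair cuts for vertex capacities.

## 1 Introduction

Vertex connectivity counts the vertex failures needed to disconnect a network. Sequentially, almost-linear time suffices to compute it [17]. Parallel algorithms have lagged behind. Gianinazzi and Hoefler [9] obtained near-linear work and poly-logarithmic depth in planar graphs and asked about sparse graphs in general. Jiang and Yun [11] answered their question with an algorithm whose work overhead and depth are both polynomial in $\kappa$ and $\log n$.

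The overhead in *work* has an explanation: for $\kappa=n^{\Omega(1)}$, the problem encodes many small dense instances of directed reachability [2, 11]. Such instances can be solved in low depth by matrix multiplication, so they do not explain the *depth*. Yet the only known way to make the depth independent of $\kappa$ has been to invert a matrix as large as the whole graph.

We show that the depth need not depend on $\kappa$, even if the work is almost linear in the size of the graph and polynomial in $\kappa$. We use approximate flows to shrink the graph to treewidth about $\kappa$, and we apply linear algebra only to matrices of that order.

Two obstacles stand in the way. First, the error of an approximate flow may be concentrated on the part of the cut that we still have to find. We therefore construct flows whose error is small *at every place*. Second, such a flow still misses a small fraction of the cut, and each attempt to find the remainder increases the width. We show that the remainder can be made to shrink much faster than the width grows.

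### 1.1 Preliminaries

Graphs are simple and undirected. We write $N(X)$ for the neighbors of $X$ outside $X$, $N[X]$ for $X\cup N(X)$, and $\mathrm{vol}(X)$ for the sum of the degrees in $X$. A *separation* $(L,S,R)$ partitions the vertices such that no edge joins $L$ and $R$. *Twins* are vertices with the same neighbors. Paths in a flow may repeat vertices, and repetitions count toward lengths and loads.

**Elimination Trees.** An *elimination tree* is a rooted tree whose nodes partition the vertices, such that the ends of each edge lie on a common root-to-leaf path. Some leaves are designated as *pieces*, and all other nodes are *blocks*. The tree has *width* $w$ if every block has at most $w$ vertices and every piece has at most $w$ neighbors. With height $H$, contracting the pieces leaves treewidth $O(wH)$.

**Model of Computation.** We count work and depth on a randomized PRAM. The notation $\tilde O$ hides factors poly-logarithmic in $n$. All algorithms succeed with high probability (w.h.p.). A procedure on a graph with $m'$ vertices and edges is *fast* if it takes $m'n^{o(1)}$ work and $n^{o(1)}$ depth. All accuracy parameters are at least $1/\mathrm{polylog}\,n$ and at most a small constant.

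**Tools.** We use the following results.

* **(T1) Min-cost flow [10].** Let the vertices and edges of an undirected graph have polynomially bounded capacities and costs. Suppose that a feasible $s$-$t$ flow of value $F$ and cost at most $\beta$ exists. A fast algorithm finds a flow of value $F$ and cost at most $(1+\epsilon)\beta$ that exceeds no capacity by a factor above $1+\epsilon$.
* **(T2) Rounding [5].** A fast algorithm turns a flow of integer value into an integral flow of the same value, rounding the load of each edge and vertex up or down. The algorithm pushes flow around cycles, and choosing the cheaper direction ensures that the cost does not increase.
* **(T3) Potentials [24].** Given edge lengths and a vertex $t$, a fast algorithm finds $\pi$ with $\pi(t)=0$ and $\pi(v)\ge \mathrm{dist}(v,t)/(1+\epsilon)$, such that $\pi$ changes along each edge by at most its length.
* **(T4) Cut-matching game [14].** On an even number $p$ of points, a randomized player chooses $\rho=O(\log^2 n)$ bisections and receives a perfect matching across each in turn. Consider the walk that in step $i$ follows the $i$-th matching with probability $1/2$. W.h.p., it leads from each point to each point with probability at least $1/(2p)$. The player is fast.
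* **(T5) Linear algebra [13].** Over a large prime field, the inverse, the rank, and a random kernel vector of a $p\times p$ matrix take $p^{\omega+o(1)}$ work and poly-logarithmic depth. Here $\omega<2.372$.

Tool (T1) requires $1/\epsilon$ to be poly-logarithmic in the size of its own input. On inputs smaller than $2^{\sqrt{\log n}}$ we substitute a sequential polynomial-time algorithm, which is fast in our sense.

### 1.2 Related Work

**Parallel Vertex Connectivity.** Building on Linial, Lovász, and Wigderson [19], Blikstad et al. [2] achieve $n^{o(1)}$ depth for every $\kappa$ with $n^{\omega+o(1)}$ work. Cheriyan and Thurimella [4] and Jiang and Yun [11] have depth polynomial in $\kappa$. Sequential algorithms include [7, 12, 17].

**Fair Cuts.** Li, Nanongkai, Panigrahi, and Saranurak [16] introduced fair cuts for edge capacities. Jiang and Yun [11] point out that the resulting way of using approximate flows had no counterpart for vertex capacities. Our construction follows the plan of repeatedly reducing a deficit from [15, 16]. Its inner loops use multiplicative weights in the manner of [1, 8].

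**Treewidth Reduction.** Marx, O'Sullivan, and Razgon [21] showed sequentially that small $s$-$t$ separators can be preserved in a graph of bounded treewidth. Our reduction uses a vertex expander hierarchy, as in [20], and groups its clusters in the spirit of unbreakable decompositions [6]. The algebraic step combines nested dissection with the rank method of [3, 19].

**Local Cuts.** Sampling sources by volume is due to [7]. Halving the set of sources while shrinking the graph is taken from the sequential approximation algorithms of Quanrud [23] and Mosenzon [22].

### 1.3 Our Contributions

| | Work | Depth |
|---|---|---|
| Cheriyan and Thurimella [4] | $\tilde O(n^2\kappa^4)$ | $O(\kappa^2\log n)$ |
| Blikstad et al. [2] | $n^{\omega+o(1)}$ | $n^{o(1)}$ |
| Jiang and Yun [11] | $\tilde O(m\,\mathrm{poly}(\kappa))$ | $\tilde O(\mathrm{poly}(\kappa))$ |
| **This paper** | $m^{1+o(1)}\kappa^{\omega-1+\delta}$ | $n^{o(1)}$ |
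| **This paper**, $(1+\epsilon)$-approximate | $m^{1+o(1)}$ | $n^{o(1)}$ |

*Table 1: Bounds for vertex connectivity. Throughout, $\delta>0$ is an arbitrarily small constant.*

**Theorem 1.1.** *Finding a minimum vertex cut of a connected graph takes $m^{1+o(1)}\kappa^{\omega-1+\delta}$ work and $n^{o(1)}$ depth.*

**Theorem 1.2.** *Given non-adjacent vertices $s,t$ and $k\le n$, finding a minimum $s$-$t$ separator, or reporting that it has more than $k$ vertices, takes $(m+nk^{\omega-1+\delta})\,n^{o(1)}$ work and $n^{o(1)}$ depth.*

**Theorem 1.3.** *For $\epsilon\ge1/\mathrm{polylog}\,n$, finding a vertex cut of size at most $(1+\epsilon)\kappa$ takes $m^{1+o(1)}$ work and $n^{o(1)}$ depth.*

For $m=O(n\kappa)$, the work in Theorem 1.1 is subquadratic up to $\kappa=n^{0.42}$ and below $n^{\omega}$ up to $\kappa=n^{0.57}$. For poly-logarithmic $\kappa$, the bounds of [11] remain better.

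For $k=\Theta(n)$, the problem in Theorem 1.2 contains dense bipartite matching and hence dense directed reachability. An exponent below $\omega-1$ would therefore improve the best known low-depth algorithm for reachability.

## 2 From Small Separators to Low Treewidth

We begin with Theorem 1.2. Replace $s$ and $t$ by sets $A$ and $B$ of $k+1$ twins each, which adds $O(nk)$ edges. If an $A$-$B$ separator of size at most $k$ exists, fix a minimum one for the analysis. It contains no twin, so it gives a separation $(L,S,R)$ with $A\subseteq L$ and $B\subseteq R$. The algorithm has two steps:

1. Compute an elimination tree of small width whose pieces avoid $S$ (this section).
2. Contract the pieces and run Gaussian elimination along the tree (Section 3).

**Theorem 2.1.** *An elimination tree with root $A\cup B$, height $O(\log^2 n)$, and width $\tilde O(k^{1+\delta})$ can be computed with $(m+nk)\,n^{o(1)}$ work and $n^{o(1)}$ depth. If $S$ exists, then w.h.p. no piece meets it.*

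The minimality of $S$ enters through one inequality.

**Observation 2.2.** *If $O$ is disjoint from $A\cup B$ and $U\in\{L,R\}$, then $|S\cap O|\le|U\cap N(O)|$.*

*Proof.* Take $|S|$ disjoint $A$-$B$ paths. Each meets $S$ once. From each vertex of $S\cap O$, follow its path into $U$ until it leaves $O$. ∎

So if every vertex of $N(O)$ sends one unit through $O$ to the other side of the cut, the flow nearly saturates $S\cap O$. We next construct such flows.

### 2.1 Parallel Fair Cuts

A *network* has a sink $t$, an independent set $Q$ of *sources*, and *inner* vertices with capacities $c(v)\ge1$. The total capacity is near-linear in the size of the network. A *route* is a path from a source through inner vertices to $t$. In particular, it never passes through another source. A *routing* gives each source routes of total weight at most one. Its *leftover* is $|Q|$ minus its total weight.

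**Lemma 2.3 (Appendix A).** *Given $\eta$ and $\Delta\ge1$, a fast algorithm returns one of the following:*

* *(a) an explicitly listed routing with leftover at most $(1+\eta)\Delta$ and loads at most $(1+\eta)c$;*
* *(b) a set $O\ni t$ without sources such that $|Q\setminus N(O)|\ge c(N(O)\setminus Q)+\Delta$.*

The leftover depends on $\Delta$ and not on $|Q|$, which lets us drive it down to a constant. Consider a graph with a sink $t$ and positive integer weights $c(v)=\tilde O(1)$ on the other vertices. A *region* is a vertex set that contains $t$.

**Lemma 2.4 (Fair cut).** *Given $\epsilon$ and a region $O$, a fast algorithm finds a region $O'\subseteq O$ with $c(N(O'))\le c(N(O))$ and explicit flow paths with the following properties. Every $y\in N(O')$ sends $c(y)$ units through $O'$ to $t$, except for at most $4$ units in total. The loads are at most $(1+\epsilon)c$.*

*Proof.* For regions $O_1\subseteq O$ with neighborhoods $Y_1$ and $Y$, and for $\alpha\ge1$, let
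$$\mathrm{def}_\alpha(O,O_1)=c(Y\setminus Y_1)-\alpha\,c(Y_1\setminus Y).$$
Let $e_\alpha(O)$ be the maximum over $O_1$. Any flow from $Y$ through $O$ with loads at most $\alpha c$ leaves at least $e_\alpha(O)$ units unsent.

If $O_2\subseteq O_1$ has neighborhood $Y_2$, then $Y\cap Y_2\subseteq Y_1$. Hence
$$\mathrm{def}_\alpha(O,O_1)+\mathrm{def}_\alpha(O_1,O_2)=\mathrm{def}_\alpha(O,O_2)-(\alpha-1)\,c\big(Y_1\setminus(Y\cup Y_2)\big).$$
This gives $e_\alpha(O_1)\le e_\alpha(O)-\mathrm{def}_\alpha(O,O_1)$.

We maintain $e_\alpha(O)\le\Delta$, starting from $\alpha=1$ and $\Delta=c(N(O))$. While $\Delta>2$, apply Lemma 2.3 with parameter $\Delta/2$. The inner vertices are $O\setminus\{t\}$ with capacities $\alpha c$, and each $y\in N(O)$ is replaced by $c(y)$ sources.

In case (a), multiply $\alpha$ by $1+\eta$. In case (b), replace $O$ by the returned region. Its deficit is at least $\Delta/2$, so its neighborhood is lighter than before. In both cases the invariant now holds for $2\Delta/3$.

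After $O(\log n)$ steps, $e_\alpha(O)\le2$. One more call with parameter $3$ must end in case (a). Choosing $\eta=\Theta(\epsilon/\log n)$ bounds the loads. ∎

### 2.2 Trimming a Region

The next lemma removes almost all of an unknown cut from a region. The growth of the boundary does *not* depend on $\epsilon$. Let all weights be $1$ (*light*) or an integer $\Lambda\ge1/\epsilon$ (*heavy*), where $\Lambda=\tilde O(1)$.

**Lemma 2.5 (Trimming).** *Given a region $O$, a fast algorithm finds a region $O'\subseteq O$ with $c(N(O'))\le O(\log^4 n)\,c(N(O))$ and the following property. Fix disjoint sets $U,S$ of heavy vertices and a set $F$ of light vertices such that*

1. *$N(U)\cap O\subseteq S\cup F$, and*
2. *$|S\cap O_1|\le|U\cap N(O_1)|$ for every region $O_1\subseteq O$.*

*Then w.h.p. $|S\cap O'|=O(\epsilon|S\cap O|+|F|/\Lambda)$.*

*Proof.* Let $c_0=c(N(O))$ and $j=|S\cap O|$. For the property, we may assume $j\ge1$.

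*Covering $S$ by paths.* Apply Lemma 2.4 to obtain a region $O_1$ and a flow. For each heavy $y\in N(O_1)$, sample $\Theta(\log n)$ of its flow paths according to their weights.

For $v\in S\cap O_1$, let $g(v)\le(1+\epsilon)\Lambda$ be the amount of flow that starts in $U$ and first leaves $U$ at $v$. The two conditions give
$$\sum_v g(v)\ \ge\ \Lambda|S\cap O_1|-4-2|F|.$$
So the number $b$ of vertices with $g(v)<\Lambda/2$ is at most $10\epsilon j+4|F|/\Lambda$. W.h.p., every other $v\in S\cap O_1$ is the first vertex outside $U$ on some sampled path. Fix such a path for $v$, and call its part up to and including $v$ the *prefix* of $v$. Different vertices get different paths.

*Advancing along the paths.* The paths may be long, so we remove their prefixes by repeated halving. Starting from $O_1$, repeat the following $\Theta(\log^2 n)$ times:

1. For each sampled path, list its vertices other than $t$ in the current region, in order. Split the list into segments of $1,2,4,\dots$ vertices.
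2. Take the graph induced by the current region. For each segment, add a vertex of weight $8\Lambda$ that is adjacent to the whole segment.
3. Apply Lemma 2.4 to the current region in this graph, and continue with the result.

The added vertices have total weight $O(c_0\log^2 n)$. Each iteration increases the weight of the region's neighborhood in the original graph by at most this amount. This proves the bound on $c(N(O'))$.

Call a vertex with a prefix *active* if it lies in the current region, and let $a$ be the number of active vertices. If a segment still meets the region after step 3, its added vertex sends its weight to $t$. If the segment lies within a prefix, this flow must pass through the at most $a+b$ remaining vertices of $S$ or through $F$. So the number $\sigma$ of such segments satisfies
$$8\Lambda\sigma-4\le2\Lambda(a+b)+2|F|.$$
As long as $a\ge a_0:=b+(|F|+2)/\Lambda$, this implies $\sigma\le a/2$.

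For an active $v$, let $u_v$ count the vertices of its prefix in the region. The segments within the prefix cover at least half of them. Thus at least $a/2$ of the numbers $u_v$ are halved in the iteration. The total bit length of the $u_v$ of active vertices is $O(a\log n)$, so it shrinks by a factor $1-\Omega(1/\log n)$. At the end $a<a_0$, and $|S\cap O'|\le a_0+b$. ∎

### 2.3 Choosing the Sinks

Trimming needs many sinks, almost all on one side of the cut. An expander hierarchy provides them. Suppose that the vertices of a graph are partitioned into *levels* $V_0,\dots,V_h$. Deleting all levels above $i$ leaves components, and the intersection of such a component with $V_i$ is a *cluster*.

Given a separation $(L,S,R)$, the *side* of a cluster is whichever of $L$ and $R$ contains more of it, with ties broken arbitrarily. Its vertices on the opposite side are *misplaced*.

**Lemma 2.6 (Appendix B).** *A fast algorithm computes levels with $h=O(\log n)$ such that every separation has at most $\gamma|S|$ misplaced vertices, where $\gamma=\tilde O(1)$.*

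Different clusters can have different sides. We group them into classes that share a side and have a small boundary, and then trim once per class. Let $\theta=2(1+\gamma)k+3$ and $\Lambda=\lceil\gamma/\epsilon\rceil$.

**Lemma 2.7.** *Let $P$ be disjoint from $A\cup B$, with $|N(P)|\le\tau$, and let $\tau'=\tau+(h+1)\theta$. We can compute an elimination forest of $G[P]$ of height $O(\log n)$ such that*

* *each block has $\tilde O(\tau')$ vertices,*
* *each piece has $O(\tau'\log^5 n)$ neighbors in $G$, and*
* *the pieces together contain $O(\epsilon\log n)\,|S\cap P|$ vertices of $S$.*

*This takes $(\mathrm{vol}(P)+k|P|)\,n^{o(1)}$ work and $n^{o(1)}$ depth.*

*Proof.* Apply Lemma 2.6 to $G[P]$.

*Forming classes.* A class $K$ has a *domain* $D_K$ and a *mass* $M_K\subseteq D_K$. We process triples $(C,i,K)$, where $C$ is a connected set of vertices of level at most $i$. We start with the components of $G[P]$, level $h$, and an empty class.

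The set $\Sigma=C\cap V_i$ lies in a single cluster. If $\Sigma$ is empty, move on to level $i-1$. Otherwise, build a network with unit capacities on $C\cup(M_K\cap N(C))$, keeping the edges incident to $C$. Join $\theta$ sources to all of $\Sigma$, join $t$ to $M_K\cap N(C)$, and apply Lemma 2.3 with $\Delta=1$.

* In case (a), add $\Sigma$ to $M_K$ and create a node containing $\Sigma$. Its children come from the components of $C\setminus\Sigma$, processed with level $i-1$ and class $K$.
* In case (b), the returned set $O$ avoids $\Sigma$, and $Y=N(O)\setminus Q$ has fewer than $\theta$ vertices. Start a class $K'$ with domain $C\setminus(O\cup Y)$ and mass $\Sigma\setminus Y$. Create a node containing $\Sigma\cup(Y\cap C)$, called the *home* of $K'$. Process the remaining components of $C$ with level $i-1$, using $K'$ for those inside $D_{K'}$ and $K$ for the others.

This yields an elimination forest. In case (b), every neighbor of $D_{K'}$ lies in $Y$ or in $N(C)\setminus M_K$. By induction, $|N(C)\setminus M_K|\le\tau+(h-i)\theta$ for every triple, and so $|N(D_K)|\le\tau'$ for every class. Two domains are either nested, or disjoint and non-adjacent. Each vertex lies in at most $h+1$ domains.

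Give a class the side of the cluster that started it. All clusters that contribute to the class have this side. Indeed, in case (a), at least $\theta-2>2(1+\gamma)k$ units pass from $\Sigma$ to $M_K$ with loads at most $2$. Some route therefore avoids $S$ and all misplaced vertices, and its ends lie on the same side.

*Trimming.* For each class $K$, take the vertices $N[D_K]$, all heavy, with the edges incident to $D_K$. For each $v\in M_K$, add a light vertex adjacent to $v$ and to a new sink $t$. Apply Lemma 2.5 to the region formed by $D_K$, the light vertices, and $t$. Let $O_K$ be the set of heavy vertices in the result.

If $v\in M_K\setminus O_K$, then $v$ or its light vertex is a neighbor of the resulting region. Hence
$$|N(O_K)|=O(\tau'\log^4 n)\qquad\text{and}\qquad|M_K\setminus O_K|=O(\Lambda\tau'\log^4 n).$$

Let $U$ be the side opposite to that of $K$, and let $F$ consist of the light vertices of $U\cap M_K$. Condition 1 of Lemma 2.5 holds because $(L,S,R)$ is a separation, and condition 2 is Observation 2.2. The masses are disjoint and the vertices of $U\cap M_K$ are misplaced. Summing over the classes gives
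$$\sum_K|S\cap O_K|=O(\epsilon h+\gamma/\Lambda)\,|S\cap P|=O(\epsilon\log n)\,|S\cap P|.$$

*Forming pieces.* Call $K'$ an *outer* class of $K$ if $D_K$ lies in $D_{K'}$ and $K'$ was started earlier. Define the piece
$$P_K=O_K\setminus\bigcup_{K'\text{ outer}}N[O_{K'}].$$
The pieces are disjoint and pairwise non-adjacent. Every neighbor of $P_K$ lies in $N(O_K)$ or in $N(O_{K'})$ for an outer class $K'$. This gives the bound on the neighbors.

Remove the vertices of the pieces from their nodes. Move each remaining vertex that lies in some $D_K\cap N(O_K)$ to the home of the outermost such class. Moving vertices to ancestors keeps the forest valid. All neighbors of $P_K$ in $P$ now lie in the home of $K$ or above it, so we can attach $P_K$ there as a leaf.

A vertex of $O_K$ that is in no piece lies in $N(O_{K'})$ for an outer class $K'$. To see this, consider the outermost class whose trimmed set contains it. So only $\tilde O(\tau')$ vertices of each mass remain outside the pieces. A block consists of vertices from one mass, one set $Y$, and one set $N(O_K)$, which bounds its size.

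Finally, each edge takes part in $O(h)$ calls, and the added sources have at most $\theta|P|$ edges. ∎

*Proof of Theorem 2.1.* Start with the root $A\cup B$ and a single piece containing all other vertices. In each round, replace every piece by the forest from Lemma 2.7.

Let $\epsilon=\log^{-a}n$ for a large constant $a$. Each round reduces the number of vertices of $S$ in pieces by a factor of at least $\log^{a-2}n$. None is left after $1+\log k/((a-2)\log\log n)$ rounds.

The bound on the neighbors of a piece starts at $\tilde O(k)$ and grows by a factor of at most $\log^6 n$ per round. It ends at $\tilde O(k^{1+6/(a-2)})$. Choose $a$ such that $6/(a-2)\le\delta$. ∎

## 3 Algorithm for Low Treewidth

Let $w=\tilde O(k^{1+\delta})$, with $w>k$, bound the width of the tree. Let $H$ be its height.

### 3.1 Contracting the Pieces

Split each piece into its components. A component with fewer than $w$ vertices becomes a block. Replace every other component by a block of $k+1$ twins that are adjacent to its neighbors. There are at most $n/w$ such components, so the new graph $G'$ has $O(n)$ vertices and $O(m+nk)$ edges.

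The set $S$ still separates $A$ from $B$ in $G'$, because each replaced component is connected and avoids $S$. Conversely, a minimum separator of size at most $k$ in $G'$ contains none of the twins, and so it is a separator in $G$. It therefore suffices to solve the problem in $G'$.

### 3.2 Gaussian Elimination

**Lemma 3.1.** *Finding a minimum $A$-$B$ separator in $G'$, or reporting that it has more than $k$ vertices, takes $(m+nw^{\omega-1})\,n^{o(1)}$ work and poly-logarithmic depth.*

*Proof.* Work over a prime field of size $n^{\Theta(1)}$. Let $Z=I-W$, where $W$ has an independent random entry for each ordered pair of adjacent vertices and is zero elsewhere.

For $|X|=|Y|$, Jacobi's identity gives
$$\det Z^{-1}[X,Y]=\pm\det Z[\overline Y,\overline X]\,/\det Z.$$
The terms of the numerator correspond to systems of $|X|$ disjoint $X$-$Y$ paths together with disjoint cycles, and different systems give different monomials. By the Schwartz–Zippel lemma, w.h.p. the rank of $Z^{-1}[X,Y]$ is the maximum number of disjoint $X$-$Y$ paths. We use this for $O(n)$ pairs $(X,Y)$. Likewise, any $O(n)$ given principal minors of $Z$ are nonzero w.h.p.

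We may assume $w=O(n)$. Call a node *large* if its subtree contains at least $w$ vertices. There are $O(Hn/w)$ large nodes. Below each of them, pack the other child subtrees into leaves with at most $2w$ vertices, all but one of which have at least $w$. The tree now has $O(Hn/w)$ nodes.

Eliminate the nodes from the leaves upward. A node holds a matrix of order $O(wH)$, indexed by its own vertices and those of its ancestors. It adds up its entries of $Z$ and the matrices from its children, eliminates its own vertices by (T5), and passes the Schur complement to its parent. The total work is $nw^{\omega-1}n^{o(1)}$.

Inverting the matrix at the root yields $Z^{-1}[A,B]$. Let $r$ be its rank. If $r=k+1$, no small separator exists.

Otherwise, pick a random row vector $a$ with $aZ^{-1}[A,B]=0$. Compute $x=aZ^{-1}[A,V(G')]$ by substitution down the tree. W.h.p., $x_v\ne0$ exactly if there are more than $r$ disjoint paths from $A$ to $B\cup\{v\}$. By Menger's theorem, this means that $v$ is reachable from $A$ after deleting any one minimum separator. By submodularity, one minimum separator has a reachable set contained in all the others. This set is the support of $x$, and we return its neighborhood. ∎

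Theorem 2.1 and Lemma 3.1 prove Theorem 1.2, after rescaling $\delta$.

## 4 Global Vertex Connectivity

Assume that $G$ is connected and not complete. Fix a minimum vertex cut $S$. Let $L$ be a component of $G-S$ with the fewest vertices, and let $R$ be the rest. We try all powers of two for $\nu$ and analyze the one with $\nu/2<\mathrm{vol}(L)\le\nu$.

### 4.1 From Connectivity to Small Territories

Both algorithms share the following sampling step, with a parameter $q\ge1$.

1. Choose a *root* $r$ uniformly at random.
2. Sample $\lceil4m/\nu\rceil$ *seeds* with probability proportional to their degrees. Discard those of degree above $4\nu/q$.
3. Make each vertex $v$ a *drain* independently with probability $\min\{1,\,q\deg(v)/(100\nu)\}$.

Suppose that all degrees in $L$ are at most $4\nu/q$. With probability $\Omega((n-\kappa)/n)$, the root lies in $R$, fewer than $q$ drains lie in $L$, and some seed $x\in L$ is not a drain. We repeat the whole procedure until this has happened w.h.p., and we analyze such a run.

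A *territory* is a set $J\subseteq V(G)\setminus N[r]$. Its graph $G_J$ has the vertices $N[J]$, the edges incident to $J$, and a sink $t$ that is adjacent to $N(J)$ and to the drains in $J$. Any set that separates a vertex of $J$ from $t$ in $G_J$ also separates it from $r$ in $G$.

A recursive call receives a set $X$ of seeds and a territory $J$. The first call receives all seeds and $J=V(G)\setminus N[r]$.

1. For each seed $x'\in X\cap J$, add $k'$ twins adjacent to $N[x']$. Give all vertices weight $\Lambda$.
2. Shrink the region $V(G_J)$, whose neighborhood consists of the twins, to a region $O$. Let $Y=N(O)\cap V(G)$.
3. Let $J'$ be the union of the components of $G-Y$ that contain a seed from $(X\cap J)\setminus(O\cup Y)$.
4. If $|X|>1$, recurse on both halves of $X$ with territory $J'$.

The two algorithms differ in $q$, $k'$, and step 2. Every neighbor of $t$ lies in $O\cup Y$. Hence $J'\subseteq J$, and $J'$ contains no drain.

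**Observation 4.1.** *W.h.p., in every call, $\mathrm{vol}(J')=O(b\,(\nu/q)\log n)$, where $b=\max\{|X|,|Y|\}$.*

*Proof.* The set $J'$ is determined by $Y$ and at most $b$ seeds, which gives $n^{O(b)}$ possibilities. A fixed set of volume $\mu$ has no drain with probability at most $e^{-q\mu/(100\nu)}$. Apply a union bound. ∎

### 4.2 Exact Connectivity

*Proof of Theorem 1.1.* Try $k=1,2,4,\dots$ until a cut of size at most $k$ appears, and return the smallest cut found. Thus $k<2\kappa$. If $k\ge n/2$, the algorithm of [2] is within our bounds, so let $k<n/2$. Only values $\nu>k/2$ need to be tried.

Set $q=1$, $k'=k$, and $\Lambda=\lceil1/\epsilon\rceil$, with $\epsilon$ as in the proof of Theorem 2.1. In step 2, apply Lemma 2.5 for as many rounds as in that proof, and then apply Lemma 2.4 once. This gives $|Y|=\tilde O(|X|k^{1+\delta})$. When $X$ is a single seed that lies in $J'$, use Theorem 1.2 to separate it from $t$ in $G_{J'}$.

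Suppose that $\kappa\le k$. We show that $L\subseteq J$ implies $L\subseteq J'$ in every call with $x\in X$. Let $U$ consist of $L$ and the twins of $x$.

Since $L$ has no drain, condition 1 of Lemma 2.5 holds with $F=\emptyset$. By Menger's theorem, $x$ is joined to the vertices of $S$ by $\kappa$ internally disjoint paths through $L$. Starting them at distinct twins gives condition 2, as in Observation 2.2. So the rounds remove all of $S$ from the region.

After the final fair cut, a vertex of $U\cap N(O)$ would send at least $\Lambda-4>0$ units to $t$ without passing through $S$, which is impossible. The set $U$ is connected and its twins lie outside $O$. Hence $U$ avoids $O\cup N(O)$, and $L\subseteq J'$. The last call for $x$ therefore finds a cut of size $\kappa$.

By Observation 4.1, a territory has volume $\tilde O(\nu k^{1+\delta})$ per seed. The twins add $O(k\nu)$ edges per seed. So the calls on each of the $O(\log n)$ recursion levels have total size $\tilde O(mk^{1+\delta})$.

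All degrees exceed $k/2$, so each final graph has $\tilde O(\nu k^{\delta})$ vertices. The $O(m/\nu)$ applications of Theorem 1.2 cost $m^{1+o(1)}k^{\omega-1+2\delta}$ work in total. Rescaling $\delta$ finishes the proof. ∎

### 4.3 Approximate Connectivity

*Proof of Theorem 1.3.* It suffices to achieve a factor $1+O(\epsilon)$. If $\kappa\le10/\epsilon$, the exact algorithm with $k\le20/\epsilon$ finds the cut. If $|L|<\epsilon\kappa$ or $\kappa>(1-\epsilon)n$, the neighborhood of a vertex of minimum degree is good enough. Assume that none of these cases applies.

Try all powers of $1+\epsilon$ for $k$, and consider $\kappa\le k\le(1+\epsilon)\kappa$. Set $q=\epsilon k$ and $k'=\lceil(1+3\epsilon)k\rceil$. The degrees in $L$ are at most $|L|+\kappa\le2|L|/\epsilon\le4\nu/q$, as required.

In step 2, apply only Lemma 2.4, with accuracy $\eta=\epsilon/(C\log n)$ and $\Lambda=\lceil C\log n\rceil$ for a large constant $C$. Then $|Y|\le k'|X|$. When $X$ is a single seed that lies in $J'$, the set $Y$ is a vertex cut of size at most $k'$. We return the smallest cut found.

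We show that $x$ stays in its territory. We maintain a set $S_J\not\ni x$ that separates $x$ from $t$ in $G_J$. Initially, $S_J$ consists of $S$ and the drains in $L$, so it has at most $(1+\epsilon)k$ vertices.

Let $U$ be the component of $x$ in $G_J-S_J$, together with the twins of $x$. All flow from $U\cap N(O)$ passes through $S_J\cap O$, so
$$|U\cap N(O)|\le(1+\eta)\,|S_J\cap O|+4/\Lambda.$$
The right side is below $k'$ as long as $|S_J|\le(1+2\epsilon)k$. Either all twins of $x$ lie in $N(O)$ or none does, so none does. Thus $N[x]$ avoids $O$, and $x\in J'$.

In $G_{J'}$, the set $(U\cap N(O))\cup(S_J\setminus O)$ separates $x$ from $t$. Its size is at most $(1+\eta)|S_J|+4/\Lambda$. Over $O(\log n)$ levels, the size stays below $(1+2\epsilon)k$.

The territories and twins have size $\tilde O(k'\nu/q)=\tilde O(\nu)$ per seed. Each recursion level therefore has total size $\tilde O(m)$. ∎

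## 5 Conclusion and Future Work

We showed that a large connectivity costs work but does not have to cost depth, and that a $(1+\epsilon)$-approximation avoids the extra work as well.

Two gaps remain. For $m=O(n\kappa)$, the bound of Theorem 1.1 is a factor $\kappa$ above that of Theorem 1.2. The loss comes from territories that are about $\kappa$ times larger than the side they contain, and we do not know how to avoid it. Moreover, our depth is $n^{o(1)}$ rather than poly-logarithmic. This comes from (T1): a version of it with near-linear work and poly-logarithmic depth would remove the loss.

## Appendix A: Routing with a Small Leftover

We prove Lemma 2.3. Let the network have $p$ vertices, and give the sources capacity $1$. For vertex lengths $\ell\ge0$ with $\ell(t)=0$, write $\|\ell\|=\sum_v c(v)\ell(v)$. Let $\mathrm{opt}(\ell,D)$ be the largest weight of a routing with loads at most $c$ that uses only routes of length at most $D$. This value is either $0$ or at least $1$.

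Before calling (T1) or (T3), we round lengths to a polynomially fine grid at the current scale. This only affects the constants in the accuracy.

**Lemma A.1.** *For any $\epsilon_0$, a fast algorithm finds at least $\mathrm{opt}(\ell,D)/\lambda$ routes from distinct sources, where $\lambda=O(1/\epsilon_0)$. They have length at most $(1+\epsilon_0)D$ and loads at most $3c$.*

*Proof.* Give the vertices costs $\ell$ and the edges at the sources cost $D$. Then join a new vertex to all sources by edges of cost zero. For each power of two $F\le|Q|$, call (T1) from this vertex with $\beta=2DF$ and $\epsilon=\epsilon_0/4$.

If $F\le\mathrm{opt}(\ell,D)$, the call succeeds. Round the flow by (T2). The total capacity is near-linear, so we can split the flow into $F$ paths by pairing the edges at each vertex and list ranking.

The average cost of the paths is at most $2D(1+\epsilon)$. So at least $\epsilon F/2$ of them cost at most $2D(1+2\epsilon)$. A path through a second source costs at least $3D$, so these paths are routes of length at most $(1+4\epsilon)D$. Each source is used at most twice. Keep one route per source, and return the largest valid family over all $F$. ∎

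**Lemma A.2.** *Given $F\ge\mathrm{opt}(\ell,D)$, a fast algorithm finds lengths $w$ with $\|w\|\le8FD$ such that every route is longer than $D/(1+\epsilon_0)^{O(\log n)}$ under $\ell+w$.*

*Proof.* For $F\ge1$, we find $w$ with $\|w\|=4FD$ and $\mathrm{opt}(\ell+w,D/(1+\epsilon_0))\le F/2$. Repeating this until $F<1$ proves the lemma.

Start with $x=1/c$, and let $u=\lceil F/(2\lambda)\rceil$. In each iteration, set $w=4FDx/\|x\|$ and apply Lemma A.1 to $\ell+w$ and $D/(1+\epsilon_0)$. If it returns fewer than $u$ routes, we are done. Otherwise, keep $u$ of them and multiply each $x(v)$ by $1+\mathrm{load}(v)/(3c(v))$.

The kept routes have length at most $D$ under both $\ell$ and $w$. So $\|x\|$ grows by a factor of at most $1+u/(12F)$. After $T$ iterations, a vertex with total load $z$ satisfies
$$2^{z/(3c(v))}\le c(v)x(v)\le p\,e^{Tu/(12F)}.$$
Hence $z/c(v)\le3\log_2p+0.37\,Tu/F$. If $Tu/F>5\log_2p$, scaling down the $Tu$ routes gives $\mathrm{opt}(\ell,D)>F$, a contradiction. So there are $O(\lambda\log n)$ iterations. ∎

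**Lemma A.3.** *Let the sources have length zero. Given $\epsilon$, $\xi$, and $D$, a fast algorithm finds routes of length at most $(1+\epsilon)D$ for some of the sources, with loads $\tilde O(1)\cdot c$. It also finds lengths $w$ on the inner vertices with $\|w\|\le\xi D|Q|$. Under $\ell+w$, every route from any other source is longer than $D$.*

*Proof.* Let $D^+=(1+\epsilon/2)D$, let $\epsilon_0=\Theta(\epsilon/\log n)$ be small enough, and let $\zeta=\min\{\epsilon,\xi\}/(128\lambda)$. Maintain a set $Q'$ of pending sources, and apply Lemma A.1 to $Q'$, the current lengths, and $D^+$.

If it returns at least $\zeta|Q'|$ routes, keep them and remove their sources from $Q'$.

Otherwise, apply Lemma A.2 with $F=\lambda\zeta|Q'|$. This gives $w'$ with $\|w'\|\le16\lambda\zeta D|Q'|$ that makes all routes from $Q'$ longer than $(1+\epsilon/4)D$. Add $w'$ to the lengths of the inner vertices. The sources with $w'(y)\le\epsilon D/4$ now have no route of length at most $D$, and we remove them from $Q'$. At most $|Q'|/2$ sources remain.

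There are $O(\zeta^{-1}\log n)$ iterations, and the added lengths have norm at most $32\lambda\zeta D|Q|$. ∎

*Proof of Lemma 2.3.* We may assume $\Delta\le|Q|$. Add an inner vertex $z$ of capacity $\Delta$ that is adjacent to $t$ and to all sources. Flow through $z$ represents the leftover. Let $\epsilon$ be a small multiple of $\eta$.

*One iteration.* We are given lengths $\ell$ on the inner vertices, with $\Phi=\|\ell\|$. We either reach case (b), or find one route per source with total length at most $(1+\eta/4)\Phi$ and loads at most $\Gamma c$, where $\Gamma=\tilde O(1)$.

Let $D_i=(1+\epsilon)^i\epsilon\Phi/|Q|$. For $i=0,1,\dots$, up to the first threshold above $2\Phi$, apply Lemma A.3 with $D_i$ and $\xi=\epsilon^2/4$ to the sources that have no route yet. Let $\ell'$ be the lengths with all additions. Let $D(y)$ be the last threshold at which $y$ received no route, or $0$ if there is none.

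Under $\ell'$, every route from $y$ has length at least $D(y)$. Summing the geometric series of thresholds gives
$$\|\ell'\|\le(1+\epsilon)\Phi+\epsilon\sum_yD(y).\tag{1}$$

Apply (T3) to the graph without the sources, where an edge $uv$ has length $(\ell'(u)+\ell'(v))/2$. For $\sigma>0$, let
$$O_\sigma=\{v:\pi(v)+\ell'(v)/2<\sigma\}.$$
An inner vertex $v$ can lie in $N(O_\sigma)$ only if $|\sigma-\pi(v)|\le\ell'(v)/2$. A source $y$ lies outside $N(O_\sigma)$ for all $\sigma\le D(y)/(1+\epsilon)$.

By sorting and prefix sums, search for a $\sigma$ at which the sources outside $N(O_\sigma)$ outnumber the total capacity of the inner vertices with $|\sigma-\pi(v)|\le\ell'(v)/2$. If there is one, some source is not adjacent to $O_\sigma$. Then $z\in N(O_\sigma)$, and its capacity $\Delta$ gives case (b).

If there is none, integrating over $\sigma$ gives $\sum_yD(y)\le(1+\epsilon)\|\ell'\|$. With (1), this yields $\sum_yD(y)\le(1+O(\epsilon))\Phi<2\Phi$. So every source has a route. The route of $y$ has length at most $(1+\epsilon)\max\{D_0,(1+\epsilon)D(y)\}$, and the total is at most $(1+\eta/4)\Phi$.

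*Averaging.* Start with $\ell=1/c$, and let $\beta=\eta/(8\Gamma)$. After each iteration, multiply $\ell(v)$ by $1+\beta\,\mathrm{load}(v)/c(v)$. Then $\Phi$ grows by a factor of at most $1+\beta(1+\eta/4)$. After $T=\lceil4\ln p/(\beta\eta)\rceil$ iterations, a vertex with total load $u$ satisfies
$$e^{\beta(1-\eta/8)u/c(v)}\le c(v)\ell(v)\le p\,e^{\beta(1+\eta/4)T}.$$
Hence $u/T\le(1+\eta)c(v)$. Averaging the routes and dropping those through $z$ gives case (a). ∎

## Appendix B: Computing the Levels

We prove Lemma 2.6. Given a set $T$ of terminals, we compute a set $X$ with $|X|\le|T|/2$ such that every separation satisfies
$$\sum_{C}\min\{|L\cap T\cap C|,\ |R\cap T\cap C|\}\le\tilde O(1)\cdot|S|,\tag{2}$$
where $C$ ranges over the components left after deleting $X$.

This suffices. Let $T_0$ contain all vertices, let $T_{i+1}$ be the set $X$ computed for $T_i$, and give each vertex the largest $i$ such that it lies in $T_i$. A cluster of level $i$ lies in $T_i$ and in one component left by $T_{i+1}$. Summing (2) over the $O(\log n)$ levels proves the lemma.

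To compute $X$, let $\eta=1/(320\rho)$, with $\rho$ from (T4), and let $\Gamma$ be a large multiple of $\eta^{-1}\log n$. We recurse on induced subgraphs. Consider one with $p$ terminals.

If $p\le1/\eta$, stop. A component with terminals on both sides contains a vertex of $S$, so (2) holds for this subgraph.

Otherwise, play the game (T4) on two copies of each terminal. For a bisection, attach each copy to its terminal. The copies in one half are sources. The other copies have capacity $1$ and are adjacent to $t$. The original vertices have capacity $\Gamma$. Apply Lemma 2.3 with $\Delta=\eta p$.

*A cut appears.* In case (b), let $Y$ be the set of original vertices in $N(O)$. Then $|Y|\le p/\Gamma$. At least $\Delta$ sources are not adjacent to $O$, and at least $\Delta$ of the other copies lie in $O$. So each side of $Y$ has at most $(1-\eta/2)p$ terminals.

Add $Y$ to $X$ and recurse on both sides. The recursion has depth $O(\eta^{-1}\log n)$, so these sets contribute at most $|T|/4$ vertices to $X$.

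*All matchings appear.* In case (a), scale the routing down and round it by (T2). This matches all but $5\eta p$ sources by paths with loads at most $\Gamma$. Complete the matching with arbitrary *fake* pairs.

Suppose that this happens in all $\rho$ rounds. For each copy, compute the probability that its walk uses a fake pair. The uniform distribution is stationary, so the average probability is at most $5\eta\rho$. Add to $X$ every terminal that has a copy with probability above $1/8$, and stop. These are at most $80\eta\rho p=p/4$ terminals.

By symmetry, let $L$ contain at most half of the copies. Consider a terminal in $L$ that was not added to $X$. With probability at least $1/4-1/8$, the walk from one of its copies ends outside $L$ without using a fake pair. It then uses a pair whose path meets $S$.

If one walk starts at every copy, each pair is crossed once in expectation in its round. Each vertex of $S$ lies on at most $\rho\Gamma$ paths. So the number of such terminals is at most $8\rho\Gamma$ times the number of vertices of $S$ in the subgraph. The subgraphs at which we stop are disjoint, which proves (2). ∎

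## References

[1] A. Bernstein, M. Probst Gutenberg, T. Saranurak. Deterministic decremental SSSP and approximate min-cost flow in almost-linear time. FOCS 2021.

[2] J. Blikstad, Y. Jiang, S. Mukhopadhyay, S. Yingchareonthawornchai. Global vs. s-t vertex connectivity beyond sequential: almost-perfect reductions and near-optimal separations. STOC 2025.

[3] J. Cheriyan. Randomized $\tilde O(M(|V|))$ algorithms for problems in matching theory. SIAM J. Comput., 1997.

[4] J. Cheriyan, R. Thurimella. Algorithms for parallel k-vertex connectivity and sparse certificates. STOC 1991.

[5] E. Cohen. Approximate max-flow on small depth networks. SIAM J. Comput., 1995.

[6] M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Minimum bisection is fixed-parameter tractable. SIAM J. Comput., 2019.

[7] S. Forster, D. Nanongkai, L. Yang, T. Saranurak, S. Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.

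[8] N. Garg, J. Könemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. SIAM J. Comput., 2007.

[9] L. Gianinazzi, T. Hoefler. Parallel planar subgraph isomorphism and vertex connectivity. SPAA 2020.

[10] B. Haeupler, Y. Jiang, Y. Long, T. Saranurak, S. Wang. Parallel $(1+\epsilon)$-approximate multi-commodity min-cost flow in almost optimal depth and work. FOCS 2025.

[11] Y. Jiang, C. Yun. Parallel small vertex connectivity in near-linear work and polylogarithmic depth. arXiv:2504.06033.

[12] Y. Jiang, C. Nalam, T. Saranurak, S. Yingchareonthawornchai. Deterministic vertex connectivity via common-neighborhood clustering and pseudorandomness. STOC 2025.

[13] E. Kaltofen, V. Pan. Processor-efficient parallel solution of linear systems II: the positive characteristic and singular cases. FOCS 1992.

[14] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM, 2009.

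[15] J. Li, O. Li. A simple and fast algorithm for fair cuts. IPCO 2025.

[16] J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA 2023.

[17] J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak, S. Yingchareonthawornchai. Vertex connectivity in poly-logarithmic max-flows. STOC 2021.

[18] J. Li. Faster parallel algorithm for approximate shortest path. STOC 2020.

[19] N. Linial, L. Lovász, A. Wigderson. Rubber bands, convex embeddings and graph connectivity. Combinatorica, 1988.

[20] Y. Long, S. Pettie, T. Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. SODA 2025.

[21] D. Marx, B. O'Sullivan, I. Razgon. Finding small separators in linear time via treewidth reduction. ACM Trans. Algorithms, 2013.

[22] R. Mosenzon. Almost-optimal approximation algorithms for global minimum cut in directed graphs. 2026.

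[23] K. Quanrud. Approximating directed connectivity in almost-linear time. 2026.

[24] V. Rozhoň, B. Haeupler, A. Martinsson, C. Grunau, G. Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. STOC 2023. (Applied with the approximate shortest paths of [18].)
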